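\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\M{\mathcal M}
\def\hk{\hat\kappa}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Isometric Extensions at the Critical Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-sided isometric extensions into $\R^m$ of an embedded hypersurface of an $n$-dimensional manifold with $C^1$ metric. Cao and Inauen showed that $C^{1,\theta}$ extensions obey a constraint on their normal derivative if $\theta>\frac12$, and may violate it if $\theta<\frac12$ and $m\ge n(n+2)$. We settle the critical case for all $m\geq 2n$: there are $C^{1,1/2}$ extensions which violate the constraint, while it holds whenever the derivative has modulus of continuity $o(r^{1/2})$. For $\theta<\frac12$ and $n\geq3$, the dimension $m=2n-1$ suffices. The same construction gives a $C^{1,1/2}$ isometric embedding into $\R^{2n}$ of every closed $n$-manifold with Lipschitz metric.
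\end{abstract}

\maketitle

\section{Introduction}

Let $(\M,g)$ be a Riemannian manifold of dimension $n\ge2$ and let $e$ be the Euclidean metric of $\R^m$. A $C^1$ immersion $u:\M\to\R^m$ is \emph{short} if $u^\sharp e\le g$ and \emph{isometric} if $u^\sharp e=g$. In coordinates the latter condition reads
\[
\nabla u^T\nabla u=g,
\]
a system of $n_*=n(n+1)/2$ equations.

By the theorem of Nash and Kuiper \cite{Nash,Kuiper}, short immersions can be uniformly approximated by $C^1$ isometric ones as soon as $m>n$. For positively curved surfaces in $\R^3$ this fails in $C^{1,\theta}$ when $\theta>\frac23$, see \cite{Borisov,CDS}. The value $\frac12$ has been proposed as the threshold \cite{Gromov}. After \cite{CDS,CHI}, the best range in codimension one is $\theta<\frac1{2n-1}$, due to Inauen \cite{In}.

More is known in higher codimension $k=m-n$. K\"all\'en \cite{K} reached every $\theta<\beta/2$ for metrics of class $C^\beta$, $\beta\le2$, when $k$ is very large. On contractible domains $m=n_*+1$ is now known to suffice for this \cite{Lew,CHIL,IL}. For general $k$, Lewicka and Li \cite{LL} obtained $\theta<(1+2n_*/k)^{-1}$. For $m=2n$, Cao and Sz\'ekelyhidi \cite{CS25} obtained $\theta<\frac1{n+2}$ on compact manifolds of dimension $n\geq3$. Zhao \cite{Zhao} improved this locally to $\frac1n$ for odd $n$ and $\frac1{n+1}$ for even $n$. In all these results, exponents near $\frac12$ require a codimension quadratic in $n$, and for $C^1$ metrics the exponent $\frac12$ itself is excluded.

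The role of $\frac12$ is clearest in the extension problem, which goes back to Jacobowitz \cite{Jac}. One-sided extensions were constructed in the class $C^1$ by Hungerb\"uhler and Wasem \cite{HW}, and in $C^{1,\theta}$ with small $\theta$ in \cite{CS19}. Building on work of De Lellis and Inauen \cite{DI}, Cao and Inauen \cite{CI} found a constraint on the normal derivative which holds for $\theta>\frac12$. They showed that it can fail for $\theta<\frac12$ if $m\ge n+2n_*$. In this paper we decide the case $\theta=\frac12$ and make the dimension linear in $n$.

Our setting is that of \cite{CI}. Let $g$ be of class $C^1$ and let $\Sigma\subset\M$ be a smooth closed hypersurface with unit normal field $\nu$. Let $f:\Sigma\to\R^m$ be a smooth isometric embedding. We write $L(X,Y)=g(\nabla_XY,\nu)$ and $\bar L$ for the second fundamental forms of $\Sigma$ and of $f$. The condition of \cite{HW} asks for a smooth field $\mu:\Sigma\to\R^m$ such that
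\begin{equation}\label{e:HW}
|\mu|=1,\qquad \mu\perp df(T\Sigma),\qquad \langle\mu,\bar L\rangle-L\ \text{ is positive definite}.
\end{equation}
Since $g$ is only $C^1$, we avoid the exponential map. We identify a neighborhood of $\Sigma$ with $\Sigma\times{]-\epsilon_0,\epsilon_0[}$ by any smooth collar whose coordinate $t$ satisfies $b:=g(\partial_t,\nu)>0$ on $\Sigma$, and we set $\Sigma_\epsilon^+=\Sigma\times[0,\epsilon[$. An \emph{isometric extension} is an isometric embedding $u:\Sigma^+_\epsilon\to\R^m$ with $u|_\Sigma=f$. For such a map we put
\[
Q_u=\langle du(\nu),\bar L\rangle-L .
\]
The constraint mentioned above is $Q_u=0$. Our constructions apply when $\theta>0$ and one of the following holds:
\begin{equation}\label{e:range}
\begin{aligned}
&\text{(a)}\quad m\ge 2n &&\text{and}\quad \theta\le\tfrac12,\\
&\text{(b)}\quad m=2n-1,\ n\ge3 &&\text{and}\quad \theta<\tfrac12,\\
&\text{(c)}\quad n<m<2n &&\text{and}\quad \theta<\big(2\lceil \tfrac{n}{m-n}\rceil-1\big)^{-1}.
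\end{aligned}
\end{equation}

\begin{theorem}\label{t:main}
Let $g$, $\Sigma$ and $f$ be as above.
\begin{enumerate}
\item Let $u$ be a $C^1$ isometric extension, in any codimension, and let $X$ be a smooth vector field on $\Sigma$, extended independently of $t$. Then
\[
\frac1{2t}\,\big|du(X)(\cdot,t)-df(X)\big|^2\longrightarrow b\,Q_u(X,X)\qquad\text{as }t\downarrow0
\]
in the sense of distributions on $\Sigma$. Hence $Q_u\ge0$, and $Q_u=0$ if $du$ has modulus of continuity $o(r^{1/2})$.
\item Assume \eqref{e:HW} and \eqref{e:range}. Then for some $\epsilon>0$ there is an isometric extension $u\in C^{1,\theta}(\Sigma_\epsilon^+;\R^m)$ with $du(\nu)=\mu$ on $\Sigma$. In particular, $Q_u$ is positive definite.
\end{enumerate}
\end{theorem}

Thus for $m\ge2n$ the constraint can fail in $C^{1,1/2}$, and cannot fail under any better modulus of continuity. The same construction yields a global statement.

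\begin{theorem}\label{t:global}
Assume \eqref{e:range} and let $\M$ be a closed $n$-manifold with a metric $g\in C^{0,2\theta}$. Every short immersion (embedding) $\M\to\R^m$ is a uniform limit of $C^{1,\theta}$ isometric immersions (embeddings). If $g\in C^2$ and $m\ge2n$, the same holds for $\theta=\frac12+\frac1{26n^3}$.
\end{theorem}

Combined with Whitney's theorems \cite{Wh}, this shows that every closed $n$-manifold with Lipschitz metric has a $C^{1,1/2}$ isometric embedding into $\R^{2n}$. For $n\ge3$ it also has $C^{1,\theta}$ isometric immersions into $\R^{2n-1}$ for all $\theta<\frac12$. In case (c) the exponent is that of \cite{In} when $m=n+1$, and it always exceeds that of \cite{LL}.

One would like Theorem \ref{t:main}\,(2) for all $m\ge n+1$ and $\theta\le\frac12$. We neither prove nor disprove this. Exponents near $\frac12$ remain open for $m\le 2n-2$ and for surfaces in $\R^3$, and so does the endpoint for $m=2n-1$.

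We describe the proof for $m=2n$. The $i$-th normal direction carries waves which oscillate mainly in $x_i$, and these remove the $i$-th row of the metric error. Different entries of the row are removed by waves with disjoint supports, so that one normal direction is enough. Such a step divides the error by the factor by which it multiplies the frequency, which gives all $\theta<\frac12$. To reach the endpoint, we observe that the largest remaining errors are finitely many single entries, each oscillating rapidly in only one variable, and that a step does not increase their number. One of them can be eliminated in each step by a pair of overlapping waves. This produces a power gain after boundedly many steps.

Several ingredients come from earlier work. The integration by parts is due to Cao, Hirsch and Inauen \cite{CHI}, and the removal of the error row by row appears in \cite{In}. Normal directions are tied to fixed directions of oscillation in \cite{Lew,CHIL}. Disjoint supports are familiar from the Euler equations \cite{DS,GR}. The reduction to a von K\'arm\'an system with a lower order term is that of Inauen and Lewicka \cite{IL}. We need a relative version of it with no loss in the exponent, and for this we cut off along level sets of the error, as in \cite{CS22}.

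Section \ref{s:rigid} proves Theorem \ref{t:main}\,(1). Section \ref{s:prelim} introduces the model problem, which is solved in Section \ref{s:stage}. Section \ref{s:iter} contains the iteration. Theorem \ref{t:main}\,(2) and Theorem \ref{t:global} follow in Sections \ref{s:flex} and \ref{s:global}.

\section{Proof of Theorem \ref{t:main}\,(1): Rigidity part}\label{s:rigid}

Take local coordinates $x'$ on $\Sigma$, let $i,j<n$, and put $z(x',t)=u(x',t)-f(x')$. Since $u$ is isometric,
\[
\langle\partial_iz,\partial_jz\rangle=g_{ij}(x',t)-g_{ij}(x',0)-\langle\partial_if,\partial_jz\rangle-\langle\partial_jf,\partial_iz\rangle .
\]
As $t\downarrow0$, the quotient $z/t$ converges locally uniformly to $Y=\partial_tu(\cdot,0)$. Therefore $t^{-1}\langle\partial_iz,\partial_jz\rangle$ converges in distributions to the left hand side of
\begin{equation}\label{e:first}
\partial_tg_{ij}-\langle\partial_if,\partial_jY\rangle-\langle\partial_jf,\partial_iY\rangle
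=2\langle\partial_i\partial_jf,Y\rangle-2g(\nabla_{\partial_i}\partial_j,\partial_t).
\end{equation}
The equality follows from $\langle\partial_if,Y\rangle=g_{it}$ and the formula for the Christoffel symbols.

Write $\partial_t=b\nu+Z$ with $Z$ tangent to $\Sigma$, so that $Y=b\,du(\nu)+df(Z)$. By the Gauss formula for $f$, the contributions of $Z$ to the right hand side of \eqref{e:first} cancel. Since $du(\nu)$ is normal to $f(\Sigma)$, what remains is $2b\,Q_u(\partial_i,\partial_j)$. Multiplying by $X^iX^j$ proves the convergence. The other two assertions follow at once. \qed

\section{Preliminaries}\label{s:prelim}

We write $\|\cdot\|_r$ for the $C^r$ norm and $a\odot b=\frac12(a\otimes b+b\otimes a)$. By \emph{row $i$} of a symmetric matrix we mean its $i$-th row and column.

\subsection{Mollification estimates}
Let $\phi_\ell\geq0$ be a standard radial mollifier supported in $B_\ell$. The first lemma is a pointwise form of the estimates in \cite{CDS}.

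\begin{lemma}\label{l:moll}
Suppose $|\nabla u-\nabla u(x)|\le\omega$ on $B_\ell(x)$, and let $\tilde u=u*\phi_\ell$. Then at the point $x$ we have $|\tilde u-u|\le\ell\omega$, $|\nabla\tilde u-\nabla u|\le\omega$ and
\[
\ell^j|\nabla^{j+1}\tilde u|\le C_j\omega\quad(j\ge1),\qquad
\ell^j\big|\nabla^j\big((u^\sharp e)*\phi_\ell-\tilde u^\sharp e\big)\big|\le C_j\omega^2\quad(j\ge0),
\]
where $C_j$ depends only on $j$ and the dimensions.
\end{lemma}

\begin{proof}
None of the left hand sides changes when a linear map is subtracted from $u$. So we may assume $\nabla u(x)=0$, and then the bounds are immediate.
\end{proof}

The next lemma allows us to mollify a rough map on only part of its domain.

\begin{lemma}\label{l:cut}
Let $\theta\le\frac12$, $u\in C^{1,\theta}$ and $G=u^\sharp e\in C^{0,2\theta}$. Let $0\le\eta\le1$ with $|\nabla\eta|\le1/\ell$. Then $u^\flat=u+\eta\,(u*\phi_\ell-u)$ satisfies
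\[
|\nabla u^\flat-\nabla u|\le C\ell^\theta,\qquad |(u^\flat)^\sharp e-G|\le C\ell^{2\theta},
\]
with $C$ independent of $\ell$ and $\eta$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma \ref{l:moll}. Fix $x$, let $P=\nabla u(x)$, and set $W(y)=P^T(u(x+y)-u(x)-Py)$. Then
\begin{equation}\label{e:W}
2\sym\nabla W(y)=G(x+y)-G(x)-(\nabla u(x+y)-P)^T(\nabla u(x+y)-P),
\end{equation}
which is $O(|y|^{2\theta})$. At the point $x$ we have
\[
(u^\flat)^\sharp e-G=2\eta\int\sym\nabla W\,\phi_\ell+2\nabla\eta\odot\int W\phi_\ell+O(\ell^{2\theta}).
\]
It remains to show that $\int W\phi_\ell=O(\ell^{1+2\theta})$. Since $\phi_\ell$ is radial, $y\phi_\ell(y)=\nabla\Phi(y)$ for some $\Phi\in C_c^\infty$. Summing over $j$ and integrating by parts twice,
\begin{align*}
\int W_i\phi_\ell&=\int_0^1\!\!\int\partial_jW_i(sy)\,\partial_j\Phi\,dy\,ds\\
&=\int_0^1\!\!\int\big[(\partial_jW_i+\partial_iW_j)(sy)\,\partial_j\Phi-\partial_jW_j(sy)\,\partial_i\Phi\big]dy\,ds .
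\end{align*}
Only $\sym\nabla W$ appears in the last line, and $\int|\nabla\Phi|\le\ell$.
\end{proof}

\subsection{The model problem}
Let $E$ and $H^1,\dots,H^k$ be smooth symmetric matrix fields on $\R^n$. They play the roles of the metric error and the second fundamental form. For $v:\R^n\to\R^k$ put
\[
\mathcal Q_H(v)=\sum_{a=1}^k\big(\nabla v^a\otimes\nabla v^a-2v^aH^a\big).
\]

\begin{definition}\label{d:adm}
An exponent $\theta\in{]0,1[}$ is \emph{admissible} for $(n,k)$ if there is $r\in\mathbb N$ with the following property. For every $R\ge1$ there are $\Gamma\ge R$, $C_1$ and a constant positive definite matrix $S$ such that, whenever $\|E\|_r+\|H\|_r\le R$, there are $v:\R^n\to\R^k$ and $w:\R^n\to\R^n$ with
\begin{gather*}
\|v\|_2+\|w\|_2\le C_1,\qquad \|\nabla^2v\|_0\le R^{-1}\Gamma^{1-\theta},\\
\|\mathcal Q_H(v)+2\sym\nabla w-S-E\|_0\le R^{-1}\Gamma^{-2\theta}.
\end{gather*}
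\end{definition}

Our constructions depend on a large parameter $\rho$. For $a>0$ and $\kappa\in{]0,\infty[^n}$ we write
\[
f=O(a;\kappa)\quad\text{if}\quad|\partial^\beta f|\le C_\beta\,a\,\kappa^\beta\ \text{ for all multi-indices }\beta,
\]
with $C_\beta$ independent of $\rho$. A scalar in place of $\kappa$ stands for the vector with equal entries. For a matrix field, $A=O(M;\kappa)$ means $A_{jl}=O(M_{jl};\kappa)$. Inequalities between such bounds are meant entrywise. We write $A\equiv B$ if $A-B=\sym\nabla w$, where $w$ and its derivatives are bounded by constants that may depend on $\rho$.

We call $(E,H)$ a \emph{state}. A \emph{move} is a map $z:\R^n\to\R^k$ with
\[
\mathcal Q_H(z)\equiv S'+E-E',
\]
where $S'$ is a constant positive semidefinite matrix. It leads to the state $(E',H+\nabla^2z)$. Moves can be composed, because
\[
\mathcal Q_H(z+z')=\mathcal Q_H(z)+\mathcal Q_{H+\nabla^2z}(z')+2\sym\nabla\Big(\sum_az'^a\nabla z^a\Big).
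\]
They are also compatible with the rescaling
\begin{equation}\label{e:scale}
(E,H,z)\mapsto\big(aE(\cdot/s),\ a^{1/2}s^{-1}H(\cdot/s),\ a^{1/2}s\,z(\cdot/s)\big),\qquad a,s>0.
\end{equation}

In each construction below the number of moves is independent of $\rho$, and each move uses boundedly many derivatives. Hence only finitely many of the constants $C_\beta$ of the initial state enter. All later constants, and the matrices $S'$, depend on the initial state only through these bounds.

\begin{lemma}\label{l:crit}
Let $0<\theta_0<1$ and $c>0$. Suppose that, for arbitrarily large $p$, there is such a sequence of moves which takes every state with $E,H=O(\rho^{-c};\rho^{-c})$ to a state with
\[
|E'|\le C\rho^{c-2\theta_0p},\qquad|H'|\le C\rho^{c+(1-\theta_0)p},
\]
and for which the sum of the matrices $S'$ is positive definite. Then every $\theta<\theta_0$ is admissible.
\end{lemma}

\begin{proof}
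Fix $p$ with $(\theta_0-\theta)p>3c$. This determines $r$. Given data bounded by $R$, apply \eqref{e:scale} with $a=\rho^{-c}$ and $s=\rho^c$, perform the moves, and scale back. The sum $v$ of the moves leaves an error of at most $C\rho^{2c-2\theta_0p}$, and $|\nabla^2v|\le C\rho^{3c+(1-\theta_0)p}$. Take $\Gamma=\rho^p$ with $\rho$ large.
\end{proof}

\subsection{Waves}
Let $F(x,t)$ be $2\pi$-periodic in $t$ with mean zero, and let $\partial_t^{-1}F$ be its primitive of mean zero. For constant $\xi\in\R^n$, evaluate all functions at $t=\xi\cdot x$. Differentiating $\partial_t^{-1}F(x,\xi\cdot x)$ gives the integration by parts formulas (cf.\ \cite{CHI})
\begin{equation}\label{e:ibp}
\xi\odot F\equiv-\sym\nabla_x\partial_t^{-1}F,\qquad F\,\xi\otimes\xi\equiv\nabla_x^2\partial_t^{-2}F,
\end{equation}
for vector valued and scalar $F$ respectively.

Let $h>0$, $\kappa\in{]0,\infty[^n}$ and $\lambda\ge\kappa_i$. A \emph{wave of type $(i,h,\kappa,\lambda)$} is a scalar function $z(x)=Z(x,\lambda x_i)$, where $Z$ is $2\pi$-periodic in $t$ with mean zero and $\partial_t^jZ=O(h;\kappa)$ for all $j\geq0$. We denote by $\hk$ the vector $\kappa$ with its $i$-th entry replaced by $\lambda$. Then $\nabla^2z=O(h\,\hk\otimes\hk;\hk)$.

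\begin{lemma}\label{l:row}
\begin{enumerate}
\item If $z$ is a wave of type $(i,h,\kappa,\lambda)$ and $H=O(h'\hk\otimes\hk;\kappa)$, then $zH\equiv O(hh'\kappa\otimes\kappa;\hk)$.
\item Let $E=O(h^2\hk\otimes\hk;\kappa)$ vanish outside row $i$, and let $J\subset\R/2\pi\mathbb Z$ be an interval independent of $\rho$. There is a wave of type $(i,h,\kappa,\lambda)$, with $Z$ supported in $\{t\in J\}$, such that
\[
\nabla z\otimes\nabla z\equiv S'+E+O(h^2\kappa\otimes\kappa;\hk).
\]
Here $S'$ is constant and dominates a positive multiple of $e_i\otimes e_i$ as a quadratic form.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescaling each variable separately, we may assume $h=1$, $\kappa=1$ and $\lambda\ge1$. Put $\xi=\lambda e_i$. For (1), write $H=H_0\,\xi\otimes\xi+\xi\odot H_1+H_2$ with coefficients $O(h';1)$ and use \eqref{e:ibp}.

For (2), write $E=f_i\,\xi\otimes\xi+\sum_{j\ne i}f_j\,\xi\odot e_j$ with all $f_j=O(1;1)$. Let $\langle\cdot\rangle$ denote the mean in $t$. Choose disjointly supported translates $p_1,\dots,p_n\in C_c^\infty(J)$ of one function, with $\langle p_j\rangle=0$ and $\langle p_j'^2\rangle=1$. Put $q_j=\alpha p_j'$, where $\alpha>0$ is such that $\langle q_j'^2\rangle=1$. Then $\langle p_j'q_j'\rangle=0$ and $\langle p_j'q_j\rangle=-\langle p_jq_j'\rangle=\alpha$. Set
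\[
Z=a_i(x)p_i(t)+\sum_{j\ne i}a_j(x)\big(p_j(t)\cos x_j+q_j(t)\sin x_j\big).
\]
A direct computation gives
\[
\langle(\partial_tZ)^2\rangle=\sum_ja_j^2,\qquad\langle\partial_tZ\,\nabla_xZ\rangle=\alpha\sum_{j\ne i}a_j^2e_j .
\]
If $a_j=O(1;1)$, then \eqref{e:ibp} yields
\[
\nabla z\otimes\nabla z\equiv\sum_ja_j^2\,\xi\otimes\xi+2\alpha\sum_{j\ne i}a_j^2\,\xi\odot e_j+O(1;\hk).
\]
With a large constant $C$, choose
\[
a_j^2=C+\frac{f_j}{2\alpha}\quad(j\ne i),\qquad a_i^2=C+f_i-\sum_{j\ne i}\frac{f_j}{2\alpha}.
\]
The claim follows with $S'=C\,\xi\otimes\xi+C\sum_{j\ne i}(\xi+\alpha e_j)\otimes(\xi+\alpha e_j)$.
\end{proof}

In the situation of (2) we say that $E$ \emph{fits} the wave and that the wave \emph{removes} $E$.

\section{Stage proposition}\label{s:stage}

\begin{proposition}\label{p:stage}
The exponent $\theta>0$ is admissible for $(n,k)$ in each of the following cases:
\begin{itemize}
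\item[(a)] $k=n$ and $\theta<\frac12+\frac1{26n^2(n-1)}$;
\item[(b)] $k=n-1$, $n\ge3$ and $\theta<\frac12$;
\item[(c)] $1\le k<n$ and $\theta<(2\lceil n/k\rceil-1)^{-1}$.
\end{itemize}
\end{proposition}

We verify the hypothesis of Lemma \ref{l:crit}. In each case every direction $i$ contributes a positive multiple of $e_i\otimes e_i$ to the matrices $S'$, so their sum is positive definite.

\begin{proof}[Proof of (a)]
{\bf Step 1. Classes of states.}
Let $K=\rho^{26}$. Let $\tau^i$ be the vector with entry $1$ at $i$ and $\rho^{-18}$ elsewhere. For a nonempty set $I\subset\{1,\dots,n\}$, let $\kappa^I$ have entries $1$ on $I$ and $\rho^{-1}$ off $I$. A \emph{piece of weight $|I|$} is a field $f\,e_i\odot e_{i'}$ with $i\ne i'$ and $f=O(1;\kappa^I)$.

We say that $(E,H)\in\mathcal X(N,a,b)$ if $H^i=O(\rho^b\,\tau^i\otimes\tau^i;1)$ for all $i$, and $E$ is the sum of
\begin{itemize}
\item a diagonal matrix which is $O(\rho^a;1)$,
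\item a matrix which is $O(\rho^{-1};1)$,
\item pieces of total weight at most $N$.
\end{itemize}
Pieces may vanish identically. Their positions and their sets $I$ will not depend on the data.

\smallskip
\emph{Claim.} For $N\geq1$, one move followed by \eqref{e:scale} with $a=s=K$ takes $\mathcal X(N,18,23)$ into $\mathcal X(N-1,8,22)$.
\smallskip

Before rescaling, we must therefore achieve $\nabla^2z^i=O(\rho^{35}\tau^i\otimes\tau^i;K)$. Errors which are $O(\rho^{-27};K)$ are harmless, and so are diagonal errors which are $O(\rho^{-18};K)$.

Choose an off-diagonal position $\{l,j\}$ which carries a piece, or any off-diagonal position if there are no pieces. Assign every other off-diagonal position to one of its two indices, different from $l$.

\smallskip
{\bf Step 2. The components $i\ne l$.}
We let $z^i$ be a sum of waves from Lemma \ref{l:row}\,(2), all with direction $i$ and $\lambda=K$. We give them disjoint intervals $J$, so that they do not interact. They remove the following terms.

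\begin{itemize}
\item The entry $E_{ii}=O(\rho^{18};1)$. Take $h=\rho^{-17}$ and $\kappa=1$. The error is $O(\rho^{-34};K)$.

\item Each piece $f\,e_i\odot e_{i'}$ assigned to $i$. Take $h=\rho^{-17}$, and let $\kappa$ be $\kappa^I$ with its $i'$-th entry replaced by $\rho^8$. The piece fits because $h^2K\rho^8=1$. The error has size $\rho^{-18}$ in position $(i',i')$, size $K^{-1}\kappa^I_{i''}$ in position $(i',i'')$ for $i''\neq i'$, and size at most $\rho^{-34}$ elsewhere. Only the positions $(i',i'')$ with $i''\in I\setminus\{i'\}$ are not harmless. Since $\hk\le K\kappa^{\{i\}}$, after rescaling they become at most $|I|$ pieces of weight one.

\item Each off-diagonal entry of the $O(\rho^{-1};1)$ matrix assigned to $i$. Proceed as for a piece with $I=\{1,\dots,n\}$, but with $h^2=\rho^{-35}$. All errors are harmless.
\end{itemize}

The sum $z^i$ is a wave of type $(i,\rho^{-17},\rho^8,K)$, for which $\hk=K\tau^i$. Hence $\nabla^2z^i$ has the required bound. Moreover $H^i=O(\rho^{-29}\hk\otimes\hk;1)$, so Lemma \ref{l:row}\,(1) gives $z^iH^i\equiv O(\rho^{-30};K)$.

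\smallskip
{\bf Step 3. The component $l$.}
Let $f\,e_l\odot e_j$ be the whole part of $E$ in position $\{l,j\}$, so that $f=O(1;1)$. We remove it, together with $E_{ll}$, without creating any piece. Put $\xi=Ke_l+\rho^8e_j$ and $z^l=z_1+z_2$, where
\begin{align*}
z_1&=\sqrt2\,a_1\cos(\rho^{24}x_l),& a_1^2&=\rho^{-48}\big(\rho^{20}+E_{ll}-\tfrac12\rho^{18}f\big),\\
z_2&=\sqrt2\,a_2\cos(\xi\cdot x),& a_2^2&=\rho^{-34}\big(C+\tfrac12f\big).
\end{align*}
For large $C$ and $\rho$ we have
\[
a_1=\rho^{-14}+O(\rho^{-16};1),\qquad a_2=O(\rho^{-17};1).
\]
By \eqref{e:ibp},
\begin{align*}
\sum_{s=1}^2\nabla z_s\otimes\nabla z_s&\equiv\rho^{48}a_1^2\,e_l\otimes e_l+a_2^2\,\xi\otimes\xi+O(\rho^{-28};K)\\
&=S'+E_{ll}\,e_l\otimes e_l+f\,e_l\odot e_j+\tfrac12\rho^{-18}f\,e_j\otimes e_j+O(\rho^{-28};K),
\end{align*}
with $S'=\rho^{20}e_l\otimes e_l+C\rho^{-34}\xi\otimes\xi$. The last two terms are harmless.

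The cross term is $2\nabla z_1\odot\nabla z_2\equiv-2z_2\nabla^2z_1$. It is a linear combination of the fields
\[
a_1a_2\,\rho^{48}e_l\otimes e_l,\qquad a_2\,\rho^{24}e_l\odot\nabla a_1,\qquad a_2\nabla^2a_1,
\]
each multiplied by the sine or cosine of $\zeta\cdot x$, where $\zeta=\xi\pm\rho^{24}e_l$. The third field is $O(\rho^{-33};1)$. In the first two we substitute
\[
\rho^{24}e_l=\sigma(\zeta-\rho^8e_j),\qquad \sigma=\frac{\rho^{24}}{K\pm\rho^{24}}\le 2\rho^{-2}.
\]
Both $\sigma^2a_1a_2$ and $\sigma a_2\nabla a_1$ are $O(\rho^{-35};1)$, and \eqref{e:ibp} eliminates every factor $\zeta$. Therefore
\[
\nabla z_1\odot\nabla z_2\equiv O(\rho^{-19};K)\,e_j\otimes e_j+O(\rho^{-27};K),
\]
which is harmless.

Finally, $z_2$ is a wave of type $(l,\rho^{-17},\rho^8,K)$, so $\nabla^2z_2$ and $z_2H^l$ are estimated as in Step 2. The function $z_1$ is a wave of type $(l,\rho^{-14},\rho^6,\rho^{24})$, for which $\hk=\rho^{24}\tau^l$ and $H^l=O(\rho^{-25}\hk\otimes\hk;1)$. Hence $\nabla^2z_1=O(\rho^{34}\tau^l\otimes\tau^l;K)$ and $z_1H^l\equiv O(\rho^{-27};K)$.

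The pieces in position $\{l,j\}$ have disappeared, and no other piece has increased its weight. This proves the claim.

\smallskip
{\bf Step 4. Conclusion.}
Let $N=n\binom n2$. Applying the claim $N$ times leads from $\mathcal X(N,18,23)$ to $\mathcal X(0,8,22)$. Now use \eqref{e:scale} with $a=\rho$ and $s=1$. The off-diagonal part of $E$ becomes a sum of $\binom n2$ pieces of weight $n$, and we are back in $\mathcal X(N,18,23)$.

The total rescaling in this cycle is $a=\rho^{26N+1}$, $s=\rho^{26N}$. Repeating the cycle and undoing the rescalings, we obtain the hypothesis of Lemma \ref{l:crit} with $c=23$, with $p$ any multiple of $26N$, and with
\[
\theta_0=\frac{26N+1}{52N}=\frac12+\frac1{26n^2(n-1)}.\qedhere
\]
\end{proof}

The other two cases share a common pattern. We put
\[
\lambda_q=\rho^q,\qquad h_q=\lambda_q^{-1-\theta_0},\qquad\delta_q=h_q^2\lambda_q^2=\lambda_q^{-2\theta_0}.
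\]
At step $q=1,2,\dots$ we add at most one wave to each component, of height $h_q$ and with $\hk\le\lambda_{q+1}$. We show that every error term created at step $q$ fits a wave of a later step, and we assign it to that wave. Each wave removes the terms assigned to it.

If $c$ is large, the entries of the initial $E$ fit the first waves, and the initial $H$ obeys all bounds used below. After step $p$ only terms assigned to later steps remain. Thus $|E'|\le C\rho^2\delta_p$ and $|H'|\le C\rho^2\lambda_p^{1-\theta_0}$, and Lemma \ref{l:crit} applies.

\begin{proof}[Proof of (b)]
Fix $\theta_0<\frac12$ and an integer $L\ge2$ with
\begin{equation}\label{e:L}
2\theta_0(L+1)\le L-1,\qquad 2\theta_0(2L+1)\le2L-1 .
\end{equation}

{\bf Step 1. Three directions share two components.}
Let $i_q\in B=\{1,2,3\}$ be congruent to $q$ modulo $3$. Let $\kappa^q$ have the entries $\lambda_{q-1/2},\lambda_{q+1/2},\lambda_q$ in the directions $i_q,i_{q+1},i_{q+2}$, and $\lambda_{q-2L}$ off $B$. At step $q$ we use a wave of type $(i_q,h_q,\kappa^q,\lambda_{q+1})$ in component $1$ or $2$, according to the parity of $q$. One checks that
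\[
\hk^{q}\le\kappa^{q+1},\qquad\hk^{q+2}\ge\rho^{3/2}\hk^q,\qquad\hk^{q+1}=\rho^{3/2}\kappa^q\ \text{ on }B,
\]
and that $h_q\le\rho^{3/2}h_{q+1}$. In particular $h_q\hk^q\otimes\hk^q$ increases when $q$ is replaced by $q+2$. So the component in use has $H=O(h_q\hk^q\otimes\hk^q;\kappa^q)$, and by Lemma \ref{l:row} the wave creates the error $O(h_q^2\kappa^q\otimes\kappa^q;\hk^q)$.

Call a matrix field supported in the positions $B\times B$ \emph{$q$-bounded} if it is $O(h_q^2\hk^q\otimes\hk^q;\kappa^q)$. Its row $i_q$ then fits the wave of step $q$. Its other entries are $(q+1)$-bounded, because $h_q\kappa^q\le h_{q+1}\hk^{q+1}$ on $B$. Hence each of its entries fits one of the waves of steps $q$, $q+1$, $q+2$. By the same inequality, the $B\times B$ part of the new error is $(q+1)$-bounded.

\smallskip
{\bf Step 2. The remaining directions.}
For each $l\ge4$ we use at step $q$, in component $l-1$, a wave of type $(l,h_q,\kappa,\lambda_q)$. Here $\kappa_l=\lambda_{q-1}$ and all other entries of $\kappa$ equal $\lambda_{q-L}$. The bound $h_q\hk\otimes\hk$ increases with $q$, so Lemma \ref{l:row}\,(1) applies again, and the error is $O(h_q^2\kappa\otimes\kappa;\hk)$. Its row $l$ has size $\delta_q\rho^{-2}$ on the diagonal and $\delta_q\rho^{-1-L}$ elsewhere. This row fits the next wave in direction $l$.

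\smallskip
{\bf Step 3. The other errors.}
All errors of step $q$ not yet assigned are $O(\delta_q\rho^{1-2L};\lambda_{q+1})$. By the first inequality in \eqref{e:L}, an entry with an index $l\ge4$ fits the wave in direction $l$ of step $q+L+1$. By the second, an entry in $B\times B$ is $(q+2L+1)$-bounded.
\end{proof}

\begin{proof}[Proof of (c)]
Let $d=\lceil n/k\rceil\ge2$, $\theta_0=\frac1{2d-1}$ and $L=2d$. We may assume $n=kd$: otherwise extend the data trivially to $\R^{kd}$ and restrict the solution. Split the directions into $k$ blocks of size $d$, and give each block its own component.

Fix a block $B$ and let $i_q$ run through it cyclically. Let $\epsilon^q$ have the entries $1$ at $i_q$, $\rho^{-1}$ on the rest of $B$, and $\rho^{-L}$ off $B$. Let $\kappa^q$ be $\lambda_q\epsilon^q$ with its $i_q$-th entry replaced by $\lambda_{q-2}$. At step $q$ we use a wave of type $(i_q,h_q,\kappa^q,\lambda_q)$. Then $\hk^q=\lambda_q\epsilon^q\le\kappa^{q'}$ for all $q'>q$.

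Estimating $zH$ directly, we find that the error of step $q$ is
\begin{equation}\label{e:errc}
O\big(h_q^2\kappa^q\otimes\kappa^q;\hk^q\big)+\sum_{0\le s<q}O\big(\delta_q\,\rho^{-(1-\theta_0)(q-s)}\epsilon^s\otimes\epsilon^s;\hk^q\big).
\end{equation}
The term $s=0$ accounts for the initial $H$.

Consider an entry with an index in $B$. Let $q'>q$ be the first step at which $i_{q'}$ is one of its indices, and call the entry $(j,l)$ with $j=i_{q'}$. It fits the wave of step $q'$ if its size is at most $\delta_{q'}\epsilon^{q'}_l$. Since $2\theta_0(d-1)=1-\theta_0$, we have
\[
\delta_{q'}/\delta_q\ge\rho^{-1+\theta_0}\ \text{ if }j\ne i_q,\qquad
\delta_{q'}/\delta_q=\rho^{-1-\theta_0}\ \text{ if }j=i_q .
\]
The first term of \eqref{e:errc} fits, because $\kappa^q_j/\lambda_q\le\delta_{q'}/\delta_q$ and $\kappa^q_l/\lambda_q\le\epsilon_l^{q'}$.

For the sum, note that $\epsilon^s_j\epsilon^s_l\le\epsilon^{q'}_l$ in all cases. As $\theta_0\le\frac13$, we also have $\rho^{-(1-\theta_0)(q-s)}\le\delta_{q'}/\delta_q$, except when $j=i_q$ and $s=q-1$. In that case $l=j$ or $l\notin B$, so $\epsilon^s_l\le\epsilon^{q'}_l$, and $\epsilon_j^s=\rho^{-1}$ supplies the missing factor.

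An entry with no index in $B$ is $O(\delta_q\rho^{-2L};\lambda_q)$. Assign it to a wave, of another block, whose direction is one of its indices and whose step $q'$ satisfies $q+L\le q'<q+L+d$. It fits because $2\theta_0(L+d)\le L$.
\end{proof}

\section{Iteration proposition}\label{s:iter}

In this section $\theta\le\frac12$ is admissible for $(n,k)$ and $m\ge n+k$. We first add a metric of a special form in one chart.

\begin{proposition}\label{p:chart}
There is a positive definite matrix $S$, and for every $\gamma\ge1$ a number $t_0>0$, with the following property. Let $\Omega\subset\R^n$ be bounded, open and convex. Let $u\in C^{1,\theta}(\bar\Omega;\R^m)$ satisfy $G:=u^\sharp e\in C^{0,2\theta}$ and $\gamma^{-1}\mathrm{Id}\le G\le\gamma\,\mathrm{Id}$. Let $\varphi\in C_c^{0,2\theta}(\Omega)$ with $0\le\varphi\le t_0$, and let $\eps>0$. Then there is $\bar u\in C^{1,\theta}(\bar\Omega;\R^m)$ with
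\[
\bar u^\sharp e=G+\varphi S,\qquad\|\bar u-u\|_0\le\eps,\qquad\|\nabla\bar u-\nabla u\|_0\le\tfrac14\gamma^{-1/2},
\]
and $\bar u=u$, $\nabla\bar u=\nabla u$ on $\{\varphi=0\}$.
\end{proposition}

\begin{proof}
{\bf Step 1. Parameters and cut-off functions.}
Let $r$ be as in Definition \ref{d:adm}. A constant $C_0$, depending only on $r$ and the dimensions, will appear in Step 3. Fix $R\ge\max\{C_0,2\}$ so large that $R^{2\theta}\ge16$ and $R^{1-\theta}\ge2C_0+2$. Let $\Gamma$, $C_1$ and $S$ be given by Definition \ref{d:adm}.

We then choose $\sigma>0$ small, then $\delta_0>0$ small depending also on $\gamma$, and finally $A$ large depending on all the data. The symbol $o(\cdot)$ refers to $A\to\infty$ and is uniform in $q$. Set
\[
\delta_q=\delta_0\Gamma^{-2\theta q},\quad t_q=\sum_{j\ge q}\delta_j,\quad\ell_q=A^{-1}\delta_q^{1/(2\theta)},\quad G_q=G+(\varphi-t_q)_+S .
\]
Thus $\ell_{q+1}=\ell_q/\Gamma$ and $t_{q+1}\le t_q/16$. The functions $\varphi$, $G$ and $G_q$ oscillate by $o(\delta_q)$ on balls of radius $\ell_q$.

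Composing $\delta_q^{-1}\varphi*\phi_{\ell_q}$ with two fixed smooth functions, we obtain cut-offs $\eta_q,\chi_q\in C_c^\infty(\Omega;[0,1])$ such that
\begin{gather*}
\eta_q=0\text{ on }\{\varphi\le t_{q+1}/4\},\qquad\eta_q=1\text{ on }\{\varphi\ge t_{q+1}/2\},\\
\chi_q=0\text{ on }\{\varphi\le t_{q+1}\},\qquad\chi_q=1\text{ on }\{\varphi\ge t_q-\sigma\delta_q\},\\
|G_{q+1}-G_q-\delta_q\chi_q^2S|\le3\sigma|S|\delta_q,\\
\ell_q^j\big(|\nabla^j\eta_q|+|\nabla^j\chi_q|\big)=o(1)\qquad(j=1,2).
\end{gather*}
Put $u_0^\flat=u$ and $u^\flat_{q+1}=u+\eta_q(u*\phi_{\ell_q}-u)$. By Lemma \ref{l:cut},
\begin{equation}\label{e:flat}
\begin{gathered}
|(u_q^\flat)^\sharp e-G|=o(\delta_q),\\
|\nabla u_q^\flat(x)-\nabla u_q^\flat(x')|=o(\delta_q^{1/2})\quad\text{for }|x-x'|\le\ell_q .
\end{gathered}
\end{equation}

{\bf Step 2. Inductive hypotheses.}
Starting from $u_0=u$, we construct $C^1$ maps $u_q$ with the following properties.
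\begin{itemize}
\item[$(1)_q$] $|u_q^\sharp e-G_q|\le\delta_q$, and $|\nabla u_q(x)-\nabla u_q(x')|\le\delta_q^{1/2}$ for $|x-x'|\le\ell_q$.
\item[$(2)_q$] $u_q=u_q^\flat$ on $\{\varphi<t_q\}$.
\item[$(3)_q$] If $q\geq1$, then $\ell_{q-1}^{-1}|u_q-u_{q-1}|+|\nabla u_q-\nabla u_{q-1}|\le C_2\delta_{q-1}^{1/2}$.
\end{itemize}
Here $C_2$ depends only on $C_1$ and the dimensions. For $q=0$ these properties hold by \eqref{e:flat}, since $G_0=G$.

\smallskip
{\bf Step 3. Inductive construction.}
We drop the index $q$ from $\delta,\ell,\eta,\chi$. Let $\tilde u=u_q*\phi_\ell$, which is defined on a fixed neighborhood of $\supp\varphi$. By the inductive hypotheses, $|\nabla\tilde u-\nabla u|\le C\delta_0^{1/2}$.

Since $\bar\Omega$ is convex, $u$ has $k$ continuous orthonormal normal fields. Fix smooth approximations of them, independently of $q$ and $A$. Projecting these onto the normal spaces of $\tilde u$ and orthonormalizing gives normal fields $\zeta_1,\dots,\zeta_k$. Let $T_1,\dots,T_n$ be the tangent fields with $\langle\partial_i\tilde u,T_j\rangle=\delta_{ij}$. Lemma \ref{l:moll} and $\ell=o(\delta^{1/2})$ give
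\begin{equation}\label{e:frame}
\ell^j\big(|\nabla^j\zeta_a|+|\nabla^jT_i|\big)\le C(\gamma)\delta^{1/2}\qquad(1\le j\le r+2).
\end{equation}
Here and below $C(\gamma)$ may also depend on $C_1$, but not on $u$.

In the variable $y=x/\ell$, define
\[
E=\delta^{-1}\big(G_q*\phi_\ell-\tilde u^\sharp e\big),\qquad H^a=\ell\,\delta^{-1/2}\langle\nabla_x^2\tilde u,\zeta_a\rangle .
\]
Extend these fields to $\R^n$ by means of a fixed cut-off in $x$ which equals $1$ near $\supp\varphi$. For small $\delta_0$ and large $A$, Lemma \ref{l:moll}, $(1)_q$ and \eqref{e:frame} give
\[
\|E\|_r+\|H\|_r\le C_0,\qquad\ell|\nabla^2\tilde u|\le C_0\delta^{1/2}.
\]
If $\chi(x)\ne1$, then $\varphi<t_q$ on $B_\ell(x)$, so $u_q=u^\flat_q$ and $G_q=G$ on this ball. Using \eqref{e:flat} in place of $(1)_q$, we obtain
\begin{equation}\label{e:cold}
|E|+|H|=o(1)\quad\text{on }\{\chi\ne1\}.
\end{equation}

Let $v,w$ be given by Definition \ref{d:adm}, and set
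\begin{align*}
z&=\ell\delta^{1/2}\chi\sum_av^a(x/\ell)\,\zeta_a+\ell\delta\chi^2\sum_jw^j(x/\ell)\,T_j,\\
u_{q+1}&=u_q+\eta(\tilde u-u_q)+z .
\end{align*}
Property $(3)_{q+1}$ follows from Lemma \ref{l:moll} and \eqref{e:frame}.

On $\{\varphi<t_{q+1}\}$ we have $z=0$ and $G_{q+1}=G$. Moreover $u_q=u$ within distance $\ell$ of this set. Hence $u_{q+1}=u^\flat_{q+1}$ there, which is $(2)_{q+1}$, and \eqref{e:flat} gives the bounds of $(1)_{q+1}$ on this set.

Every ball of radius $\ell$ which is not contained in this set lies in $U=\{\varphi>t_{q+1}/2\}$. On $U$ we have $u_{q+1}=\tilde u+z$. We use
\[
\langle\partial_i\tilde u,\partial_jz\rangle=\partial_j\langle\partial_i\tilde u,z\rangle-\langle\partial_i\partial_j\tilde u,z\rangle,
\]
together with \eqref{e:frame} and the bounds on $\nabla\chi$. This gives
\[
\delta^{-1}\big(u_{q+1}^\sharp e-\tilde u^\sharp e\big)=\chi^2\big(\nabla_yv^T\nabla_yv+2\sym\nabla_yw\big)-2\chi\sum_av^aH^a+\mathcal R,
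\]
where $|\mathcal R|\le C(\gamma)\delta^{1/2}+o(1)$. Since $\tilde u^\sharp e=G_q-\delta E+o(\delta)$, it follows that
\begin{align*}
\delta^{-1}\big(u_{q+1}^\sharp e-G_{q+1}\big)={}&\chi^2\big(\mathcal Q_H(v)+2\sym\nabla_yw-S-E\big)\\
&+(\chi^2-1)E+2(\chi^2-\chi)\sum_av^aH^a+\mathcal R',
\end{align*}
where $|\mathcal R'|\le3\sigma|S|+C(\gamma)\delta^{1/2}+o(1)$. The first term is at most $\frac12\Gamma^{-2\theta}$. The next two are $o(1)$ by \eqref{e:cold}. By our choice of $\sigma$, $\delta_0$ and $A$, the total is at most $\Gamma^{-2\theta}$. This is the first bound in $(1)_{q+1}$.

The second bound follows from $\ell_{q+1}=\ell/\Gamma$ and the estimate
\[
\ell\delta^{-1/2}|\nabla^2u_{q+1}|\le C_0+\tfrac12\Gamma^{1-\theta}+C(\gamma)\delta^{1/2}+o(1)\le\Gamma^{1-\theta}\quad\text{on }U .
\]

{\bf Step 4. Conclusion.}
By $(3)_q$, the maps $u_q$ converge in $C^1$ to a map $\bar u$, which satisfies the two closeness estimates when $\delta_0$ is small and $A$ is large. By $(1)_q$, we have $\bar u^\sharp e=G+\varphi S$. By $(2)_q$, each $u_q$ equals $u$ near $\{\varphi=0\}$. Finally, for $\ell_{q+1}<|x-x'|\le\ell_q$,
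\[
|\nabla\bar u(x)-\nabla\bar u(x')|\le\delta_q^{1/2}+2C_2\sum_{j\ge q}\delta_j^{1/2}\le C(A\Gamma)^\theta|x-x'|^\theta .
\]
Thus $\bar u\in C^{1,\theta}$.
\end{proof}

The map $\bar u$ is as regular as $u$ was assumed to be. We can therefore apply the proposition repeatedly, in different charts, without any loss.

\begin{proposition}\label{p:add}
Let $\mathcal N$ be a compact $n$-manifold, possibly with boundary. Let $u\in C^{1,\theta}(\mathcal N;\R^m)$ be an immersion with $u^\sharp e\in C^{0,2\theta}$. Let $T\in C^{0,2\theta}$ be a symmetric tensor supported in the interior of $\mathcal N$. Assume $T=\psi P$, where $\psi\ge0$ is a function and $P$ is continuous and positive definite.

Then for every $\eps>0$ there is $\bar u\in C^{1,\theta}$ with $\bar u^\sharp e=u^\sharp e+T$ and $\|\bar u-u\|_0\le\eps$, such that $\bar u=u$ and $d\bar u=du$ on $\{T=0\}$. If $u$ is an embedding, $\bar u$ can be chosen to be an embedding.
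\end{proposition}

\begin{proof}
Take a chart around a point $x\in\supp T$. Choose a basis of the symmetric matrices which consists of positive definite matrices and in which $P(x)$ has positive coordinates. Near $x$ the coordinates of $T$ in this basis are nonnegative functions of class $C^{0,2\theta}$.

A smooth partition of unity now writes $T$ as a finite sum of terms $\varphi S_0$. In each term, $S_0$ is constant and positive definite in a convex chart $\Omega$, and $0\le\varphi\in C_c^{0,2\theta}(\Omega)$ vanishes where $T$ does. A linear change of coordinates makes $S_0=S$.

We add these terms one after the other. For a given term, let $G$ be the metric induced by the current map, and choose $\gamma$ suitable for both $G$ and $G+\varphi S$. Split $\varphi$ into equal parts bounded by $t_0(\gamma)$, and apply Proposition \ref{p:chart} to each part in turn.

It remains to see that each application preserves injectivity. If $x,x'\in\Omega$ are close, in terms of the modulus of continuity of $\nabla u$, then $|u(x)-u(x')|\ge\frac12\gamma^{-1/2}|x-x'|$. Hence $|\bar u(x)-\bar u(x')|\ge\frac14\gamma^{-1/2}|x-x'|$. For all other pairs with a point in $\supp\varphi$, the distance $|u(x)-u(x')|$ has a positive lower bound, and it suffices to take $\eps$ small.
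\end{proof}

\section{Proof of Theorem \ref{t:main}\,(2): Flexibility part}\label{s:flex}

{\bf Step 1. Short extension.}
Write $\partial_t=b\nu+Z$ on $\Sigma$ as in Section \ref{s:rigid}, and put $Y=b\mu+df(Z)$. This field is of class $C^1$. There is a $C^2$ map $u_1$ on a two-sided collar with $u_1=f$ and $\partial_tu_1=Y$ at $t=0$. Indeed, in a chart of $\Sigma$ one can take
\[
f(x')+t\int Y(x'+ty)\phi(y)\,dy,
\]
with a mollifier $\phi$ on $\R^{n-1}$, and these maps are glued by a partition of unity on $\Sigma$. For a large constant $\Lambda$, set
\[
u_0=u_1-\Lambda t^2\mu .
\]
On $\Sigma$ we have $du_0(\nu)=\mu$ and $u_0^\sharp e=g$. Hence $g-u_0^\sharp e=tP$ with $P$ continuous.

At $t=0$ the tangential entries $P_{ij}$ are given by the left hand side of \eqref{e:first}. So they equal $2b(\langle\mu,\bar L_{ij}\rangle-L_{ij})$, and this block is positive definite by \eqref{e:HW}. The term $-\Lambda t^2\mu$ contributes $4\Lambda b\,dt\otimes dt$ to $P$ at $t=0$. Therefore $P$ is positive definite on $\Sigma$ when $\Lambda$ is large. For small $\epsilon$ it remains so on $\mathcal N=\Sigma\times[-3\epsilon,3\epsilon]$, and $u_0$ is an embedding of $\mathcal N$.

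\smallskip
{\bf Step 2. Isometric extension.}
Let $\psi(t)\ge0$ be smooth, equal to $1$ for $t\le\epsilon$ and to $0$ for $t\ge2\epsilon$. Put $T=\psi(t)\,t_+P$. This tensor is Lipschitz, because $g-u_0^\sharp e$ is $C^1$ and vanishes on $\Sigma$.

By \eqref{e:range} and Proposition \ref{p:stage}, the exponent $\theta$ is admissible for some $k\le m-n$. Proposition \ref{p:add} gives an embedding $u\in C^{1,\theta}(\mathcal N;\R^m)$ with $u^\sharp e=u_0^\sharp e+T$, which equals $g$ on $\Sigma_\epsilon^+$. Since $T$ vanishes on $\Sigma$, we have $u=f$ and $du(\nu)=du_0(\nu)=\mu$ there. \qed

\section{Proof of Theorem \ref{t:global}}\label{s:global}

Let $u$ be a short immersion or embedding. After multiplying it by a factor slightly less than $1$ and approximating in $C^1$, we may assume that $u$ is smooth and that $T=g-u^\sharp e$ is positive definite. Under \eqref{e:range}, the conclusion follows from Propositions \ref{p:stage} and \ref{p:add}.

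Now let $g\in C^2$, $m\ge2n$ and $\theta=\frac12+\frac1{26n^3}$. This exponent is admissible by Proposition \ref{p:stage}\,(a), and it is less than $\frac23$. In the proof of Proposition \ref{p:add}, all the functions $\varphi$ and all the intermediate metrics $G$ are now $C^2$. So it suffices to prove Proposition \ref{p:chart} for this $\theta$ with $G,\varphi\in C^2$. We have $\ell_q\le A^{-1}\delta_q^{3/4}$, and the regularity of $G$ and $\varphi$ was used in three places.

\emph{The cut-offs.} Since $\varphi\ge0$ is $C^2$ with compact support, $|\nabla\varphi|\le C\varphi^{1/2}$. Thus $\varphi$ oscillates by $o(\delta_q)$ on those balls of radius $\ell_q$ which meet $\{\varphi\le2t_q\}$. This is all that the cut-offs and the inclusions between level sets require. It also gives $|\nabla\eta_q|\le C\delta_q^{-1/2}$.

\emph{The estimate $G_q*\phi_{\ell_q}-G_q=o(\delta_q)$.} Mollification changes $G$ by $O(\ell_q^2)$. The same holds for $(\varphi-t_q)_+$, except within distance $\ell_q$ of $\{\varphi=t_q\}$, where the oscillation bound above applies.

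\emph{Lemma \ref{l:cut}.} The right hand side of \eqref{e:W} is now a linear function of $y$ plus $O(|y|^{2\theta})$. The linear part integrates to zero against $\phi_\ell$, and contributes $O(\ell^2)$ to $\int W\phi_\ell$. The metric error of $u^\flat_{q+1}$ is therefore $O(\ell_q^{2\theta}+\ell_q^2\delta_q^{-1/2})=o(\delta_q)$, so \eqref{e:flat} still holds.

The rest of the proof is unchanged. \qed

\begin{thebibliography}{99}

\bibitem{Borisov} Yu. F. Borisov, The parallel translation on a smooth surface I--IV. {\it Vestnik Leningrad. Univ.} 13, 14 (1958, 1959).

\bibitem{CHI} W. Cao, J. Hirsch and D. Inauen, A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent. arXiv:2503.13867.

\bibitem{CHIL} W. Cao, J. Hirsch, D. Inauen and M. Lewicka, Full flexibility of the Monge--Amp\`ere system in codimension $d_*-d+1$. arXiv:2603.28909.

\bibitem{CI} W. Cao and D. Inauen, Rigidity and flexibility of isometric extensions. {\it Comment. Math. Helv.} 99 (2024), 39--80.

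\bibitem{CS19} W. Cao and L. Sz\'ekelyhidi Jr., $C^{1,\alpha}$ isometric extensions. {\it Comm. Partial Differential Equations} 44 (2019), 613--636.

\bibitem{CS22} W. Cao and L. Sz\'ekelyhidi Jr., Global Nash--Kuiper theorem for compact manifolds. {\it J. Differential Geom.} 122 (2022), 35--68.

\bibitem{CS25} W. Cao and L. Sz\'ekelyhidi Jr., On the isometric version of Whitney's strong embedding theorem. arXiv:2306.12879.

\bibitem{CDS} S. Conti, C. De Lellis and L. Sz\'ekelyhidi Jr., $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings. In {\it Nonlinear Partial Differential Equations}, Abel Symp. 7, Springer, 2012, 83--116.

\bibitem{DS} S. Daneri and L. Sz\'ekelyhidi Jr., Non-uniqueness and $h$-principle for H\"older-continuous weak solutions of the Euler equations. {\it Arch. Ration. Mech. Anal.} 224 (2017), 471--514.

\bibitem{DI} C. De Lellis and D. Inauen, $C^{1,\alpha}$ isometric embeddings of polar caps. {\it Adv. Math.} 363 (2020), 106996.

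\bibitem{GR} V. Giri and R.-O. Radu, The Onsager conjecture in 2D: a Newton--Nash iteration. {\it Invent. Math.} 238 (2024), 691--768.

\bibitem{Gromov} M. Gromov, Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems. {\it Bull. Amer. Math. Soc.} 54 (2017), 173--245.

\bibitem{HW} N. Hungerb\"uhler and M. Wasem, The one-sided isometric extension problem. {\it Results Math.} 71 (2017), 749--781.

\bibitem{In} D. Inauen, Flexibility of codimension one $C^{1,\theta}$ isometric immersions. arXiv:2603.08382.

\bibitem{IL} D. Inauen and M. Lewicka, Flexibility for the Monge--Amp\`ere system implies flexibility for isometric immersions into Riemannian manifolds. arXiv:2611.24712.

\bibitem{Jac} H. Jacobowitz, Extending isometric embeddings. {\it J. Differential Geom.} 9 (1974), 291--307.

\bibitem{K} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity. {\it Ark. Mat.} 16 (1978), 29--50.

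\bibitem{Kuiper} N. H. Kuiper, On $C^1$-isometric imbeddings I, II. {\it Indag. Math.} 17 (1955), 545--556, 683--689.

\bibitem{Lew} M. Lewicka, Full flexibility of isometric immersions of metrics with low H\"older regularity in Poznyak theorem's dimension. arXiv:2511.16305.

\bibitem{LL} M. Lewicka and H. Li, Flexibility of the isometric immersion system in arbitrary dimension and codimension and the energy scaling of prestrained thin films. arXiv:2607.15838.

\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings. {\it Ann. of Math.} 60 (1954), 383--396.

\bibitem{Wh} H. Whitney, The self-intersections of a smooth $n$-manifold in $2n$-space; The singularities of a smooth $n$-manifold in $(2n-1)$-space. {\it Ann. of Math.} 45 (1944), 220--246, 247--293.

\bibitem{Zhao} Z. Zhao, A Nash--Kuiper theorem for isometric immersions in a high codimension. arXiv:2507.15808.

\end{thebibliography}
\end{document}
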